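\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\Large\bf Large Deviation Principle for Invariant Measures of Multi-Scale SPDEs with General Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{145mm}
{\bf Abstract.} We study the small noise limit of the invariant measures of dissipative multi-scale SPDEs with locally monotone coefficients. The Freidlin-Wentzell theorem on invariant measures assumes that the limiting dynamics has finitely many recurrent classes. We prove the large deviation principle, with an explicit rate function, under a spectral condition instead: no ergodic measure of the averaged equation has more than two zero Lyapunov exponents. The attractor may be chaotic, with any number of unstable directions and uncountably many classes. The number two is optimal. We construct a diffusion in $\R^3$ with $C^{1,\vartheta}$ drift and identity noise whose invariant measures satisfy no large deviation principle, and such examples with $C^k$ drift in $\R^{k+2}$. The main tools are a flux balance for rate functions and a Sard type theorem for the recurrent set. Applications include the 2D Navier-Stokes equations with a deterministic force, reaction-diffusion equations and the Lorenz system.

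\vspace{3mm}{\bf Keywords:} SPDE; Multi-scale; Large deviation principle; Invariant measure; Lyapunov exponent; Navier-Stokes equation.
\end{minipage}
\end{center}

\section{Introduction}

The theory of Freidlin and Wentzell \cite{FW} has two parts. The first is a large deviation principle (LDP) for trajectories on a fixed time interval. The second uses it to describe the long run: the invariant measures satisfy an LDP whose rate function is a minimum over trees. The second part rests on the assumption that the recurrent set of the unperturbed system consists of finitely many equivalence classes \cite[Chapter 6, Condition (A)]{FW}.

For SPDEs the first part is well developed, largely through the weak convergence method \cite{BD}. Slow-fast reaction-diffusion systems were treated by Hu, Salins and Spiliopoulos \cite{HSS}. Hong, Li and Liu \cite{HLL} proved the finite time LDP in the locally monotone framework \cite{LR} for
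\begin{equation}\label{sys}
\left\{\begin{aligned}
dX_t&=[A(X_t)+F_1(X_t,Y_t)]dt+\sqrt\eps\,G_1(X_t)dW_t,\\
dY_t&=\frac1\alpha F_2(X_t,Y_t)dt+\frac1{\sqrt\alpha}G_2dW_t,
\end{aligned}\right.
\end{equation}
where $\alpha=\alpha(\eps)$ and $\alpha/\eps\to0$. Their result was extended in \cite{HLY}.

Much less is known about the second part, even without a fast component. Sowers \cite{So} and Cerrai and R\"ockner \cite{CR} considered reaction-diffusion equations with one globally attracting equilibrium. The analogous results for the 2D Navier-Stokes equations are in \cite{BC,CP}. Martirosyan \cite{M1} treated wave equations with finitely many equilibria. For the Navier-Stokes equations with a general force, he proved exponential tightness and concentration near the $\omega$-limit points, and obtained the LDP when the limiting dynamics is trivial \cite{M2}. Liu, Tang and Zhang \cite{LTZ} approach locally monotone equations through their stationary solutions. Puhalskii \cite{Pu} derives the LDP for invariant measures from the path LDP under a finiteness condition on the attracting points. As far as we know, every general result uses a finiteness assumption of this kind. For chaotic systems it is very hard to check, and it need not hold.

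The aim of this work is to find out when that assumption can be dropped. For \eqref{sys}, with noise acting on sufficiently many modes, we prove the following.
\begin{itemize}
\item With no assumption on the attractor, the invariant measures are exponentially tight and every subsequential rate function satisfies a flux balance (Theorem \ref{t1}).
\item If zero has multiplicity at most two in the Lyapunov spectrum of each ergodic measure of the averaged equation, the full LDP holds. Its rate function is a limit of Freidlin-Wentzell tree formulas (Theorem \ref{t2}).
\item With three zero exponents the LDP can fail, even for identity noise in $\R^3$ (Theorem \ref{t3}).
\end{itemize}

We compare two possible rate functions through their difference $f$. The flux balance forces the values of $f$ on the recurrent set to fill an interval. Balance equations for rate functions were used in \cite{Pu}, and the search for a gap in the range of $f$ comes from weak KAM theory \cite{FFR}. A feedback control based on determining modes \cite{FP} shows that $|f(x)-f(y)|\le C|x-y|^2$ on this set. It remains to prove a Sard theorem, namely that the range of $f$ is a null set. For smooth flows in dimension at most three this follows from the work of Fathi, Figalli and Rifford \cite{FFR}. Their argument depends on the dimension of the phase space. We use entropy instead, with partitions as in \cite{Ma1,LY}, to show that hyperbolic directions carry no information about $f$. Only the neutral directions then have to be counted. The counterexample is built on Whitney's arc \cite{Wh}, which Mather \cite{Mat} used to construct large Aubry sets.

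Section 2 contains the hypotheses and the main results, and Section 3 gives examples. In Section 4 we study the skeleton equation and the stochastic control problem. The theorems are proved in Section 5.

\section{Main Results}

\subsection{Mathematical framework}

Let $V_i\subset H_i\subset V_i^*$, $i=1,2$, be Gelfand triples, with $V_i$ separable and reflexive and $V_1\subset H_1$ compact. We write $|\cdot|$ for Hilbert norms, $\|\cdot\|$ for the norm of $V_1$ and $\la\cdot,\cdot\ra$ for dualities, and we normalize so that $|u|\le\|u\|$. Let $W$ be a cylindrical Wiener process on a separable Hilbert space $U$. The coefficients are measurable maps
\[
A:V_1\to V_1^*,\quad F_1:H_1\times H_2\to H_1,\quad G_1:H_1\to L_2(U,H_1),\quad F_2:H_1\times V_2\to V_2^*,
\]
and $G_2\in L_2(U,H_2)$. Single-scale equations correspond to $H_2=\{0\}$. Fix $K,\theta,\kappa>0$, $\beta\ge0$, $\gamma>1$, and put $\rho(v)=K(1+\|v\|^2)(1+|v|^2)^\beta$.

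\begin{hypothesis}\label{h1}
The map $F_1$ is Lipschitz and $G_1$ is bounded and Lipschitz. For $u,v\in V_1$:
\begin{enumerate}
\item[{\bf(A1)}] $A$ is hemicontinuous.
\item[{\bf(A2)}] $2\la A(u)-A(v),u-v\ra\le-\theta\|u-v\|^2+\rho(v)|u-v|^2$.
\item[{\bf(A3)}] $\|A(u)\|_{V_1^*}^2\le\rho(u)$.
\end{enumerate}
\end{hypothesis}

\begin{hypothesis}\label{h2}
For $x,x'\in H_1$ and $y,y'\in V_2$:
\begin{enumerate}
\item[{\bf(H1)}] $F_2$ is jointly hemicontinuous.
\item[{\bf(H2)}] $2\la F_2(x,y)-F_2(x,y'),y-y'\ra\le-\kappa|y-y'|^2$, and\\ $\la F_2(x,y)-F_2(x',y),y'\ra\le K|x-x'||y'|$.
\item[{\bf(H3)}] $\la F_2(x,y),y\ra\le K(1+|x|^2+|y|^2)-\theta\|y\|_{V_2}^\gamma$.
\item[{\bf(H4)}] $\|F_2(x,y)\|_{V_2^*}^{\gamma/(\gamma-1)}\le K(1+\|y\|_{V_2}^\gamma)(1+|y|^2)^\beta+K|x|^2$.
\end{enumerate}
\end{hypothesis}

These are the hypotheses of \cite{HLL} with quadratic coercivity and bounded noise in the slow equation. Long time statements also need dissipativity and some nondegeneracy. Fix an orthonormal basis of $H_1$, and let $\Pi_N$ be the projection onto its first $N$ vectors.

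\begin{hypothesis}\label{h3}\
\begin{enumerate}
\item[{\bf(D)}] There is $a>0$ such that for all $u\in V_1$ and $y\in V_2$,
\[2\la A(u)+F_1(u,y),u\ra+2a\la F_2(u,y),y\ra\le K-\theta(\|u\|^2+|y|^2).\]
\item[{\bf(N)}] For some $N\ge N_0$ there is a bounded measurable map $\Xi:H_1\to L(H_1,U)$ with $G_1(u)\Xi(u)=\Pi_N$.
\end{enumerate}
\end{hypothesis}

The finite number $N_0$ is specified in Lemma \ref{track} and does not depend on $G_1$. Thus the slow noise may have finite rank. The fast noise may be arbitrarily degenerate.

We use the following facts from \cite[Lemma 2.1, Section 4.1, and Step 3 of the proof of Theorem 5.1]{HLL}. System \eqref{sys} is well posed. The frozen equation $dY^x=F_2(x,Y^x)dt+G_2dW$, $Y^x_0=0$, has a unique invariant law $\mu^x$. The averaged coefficient $\bar F_1(x)=\int F_1(x,y)\mu^x(dy)$ is Lipschitz, and
\begin{equation}\label{erg}
\E\Big|\frac1t\int_0^t\big(F_1(x,Y_s^x)-\bar F_1(x)\big)ds\Big|^2\le\frac{C(1+|x|^2)}t .
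\end{equation}
For $x\in H_1$ and $\phi\in L^2(0,T;U)$, the skeleton equation
\begin{equation}\label{skel}
\dot\psi=A(\psi)+\bar F_1(\psi)+G_1(\psi)\phi,\qquad\psi_0=x,
\end{equation}
has a unique solution $\psi^{x,\phi}\in C([0,T];H_1)\cap L^2(0,T;V_1)$.

Write $\Phi_t(x)=\psi_t^{x,0}$ for the averaged flow and $\Phi=\Phi_1$. Let $S_M=\{\phi:\int|\phi|^2dt\le M\}$. The action and the quasi-potential are
\begin{gather*}
J_T(\psi)=\inf\Big\{\frac12\int_0^T|\phi_t|^2dt:\ \psi=\psi^{\psi_0,\phi}\Big\},\\
Q(x,y)=\lim_{\delta\downarrow0}\inf\{J_T(\psi):T\ge1,\ \psi_0=x,\ |\psi_T-y|<\delta\}.
\end{gather*}
The \emph{recurrent set} is $\cR=\{x:Q(x,x)=0\}$. Two points of $\cR$ belong to the same \emph{class} if $Q(x,y)=Q(y,x)=0$. By Lemma \ref{qp} below, $\cR$ is compact and nonempty, and $Q$ is finite and continuous on $\cR\times\cR$.

\begin{definition}
A function $i:\cR\to[0,\infty)$ with $\min i=0$ is \emph{balanced} if $i(y)\le i(x)+Q(x,y)$ on $\cR\times\cR$ and if, for every partition of $\cR$ into two nonempty compact sets $\cR_1,\cR_2$,
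\begin{equation}\label{bal}
\min_{x\in\cR_1,\,y\in\cR_2}\big(i(x)+Q(x,y)\big)=\min_{x\in\cR_1,\,y\in\cR_2}\big(i(y)+Q(y,x)\big).
\end{equation}
\end{definition}

For a finite set $D\subset\cR$ and $z\in D$, let $t_D(z)$ be the minimum of $\sum_{x\to y}Q(x,y)$ over the spanning trees of $D$ oriented towards $z$. Put $i_D=t_D-\min t_D$. This is the formula of \cite[Chapter 6]{FW}.

\subsection{Main results}

Assume $\alpha/\eps\to0$ as $\eps\to0$. Let $\hat\nu^\eps$ be any invariant probability measure of \eqref{sys}, and let $\nu^\eps$ be its slow marginal. Such measures exist by the Krylov-Bogoliubov argument when $V_2\subset H_2$ is compact. Uniqueness is not needed. All LDPs have speed $1/\eps$.

\begin{theorem}\label{t1}
Assume Hypotheses \ref{h1}--\ref{h3}.

(i) Every sequence $\eps_n\to0$ has a subsequence along which $\nu^\eps$ satisfies the LDP on $H_1$ with a good rate function $I$. The restriction of $I$ to $\cR$ is balanced, and
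\begin{equation}\label{rep}
I(y)=\min_{x\in\cR}\big(I(x)+Q(x,y)\big),\qquad y\in H_1.
\end{equation}

(ii) Suppose in addition:
\begin{enumerate}
\item[{\bf(Z)}] Every $f:\cR\to\R$ with $|f(x)-f(y)|\le Q(x,y)+Q(y,x)$ has a Lebesgue null range.
\end{enumerate}
Then the whole family $\nu^\eps$ satisfies the LDP, with the good rate function
\begin{equation}\label{tree}
I(y)=\lim_{D\to\cR}\ \min_{x\in D}\big(i_D(x)+Q(x,y)\big).
\end{equation}
Here the finite sets $D\subset\cR$ converge to $\cR$ in the Hausdorff distance.
\end{theorem}

Condition (Z) is obvious if there are countably many classes. To verify it in general we need differentiability of the time-one map.
\begin{enumerate}
\item[{\bf(S)}] $\Phi$ is Fr\'echet differentiable on $H_1$, $D\Phi$ is $\vartheta$-H\"older on bounded sets for some $\vartheta\in(0,1)$, and $D\Phi(x)$ is injective for $x\in\cR$.
\end{enumerate}
The map $\Phi$ is compact by Lemma \ref{basic}, hence so is $D\Phi(x)$. Every $\Phi$-ergodic measure on $\cR$ therefore has Lyapunov exponents of finite multiplicity. We call the measure \emph{mildly degenerate} if the exponent zero has multiplicity at most two. The flow direction is included in this count.

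\begin{theorem}\label{t2}
Assume Hypotheses \ref{h1}--\ref{h3} and (S). Suppose that every class, with at most countably many exceptions, carries a mildly degenerate ergodic measure. Then (Z) holds, and $\nu^\eps$ satisfies the LDP with the rate function \eqref{tree}.

In particular this is true if every ergodic measure of $\Phi$ has at most two zero Lyapunov exponents.
\end{theorem}

\begin{theorem}\label{t3}
Let $k\ge1$, $\vartheta\in(0,1)$ and $n=k+2$. There is a globally Lipschitz vector field $b\in C^{k,\vartheta}_{loc}(\R^n;\R^n)$, with $b(x)+2x$ bounded, such that the invariant measures of
\[dX_t=b(X_t)dt+\sqrt\eps\,dW_t\]
do not satisfy the LDP with any rate function.
\end{theorem}

For $k=1$ this example satisfies Hypotheses \ref{h1}--\ref{h3} and (S), and it has only three Lyapunov exponents. So two cannot be replaced by three in Theorem \ref{t2}.

\begin{Rem}
We do not know whether a counterexample with $C^\infty$ drift exists. By Theorem \ref{t1} it would have to violate (Z). Whether that can happen is closely related to Mather's open problem on quotient Aubry sets of smooth Lagrangians, see \cite{Mat,FFR}.
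\end{Rem}

\section{Examples}

In this section $G_1$ is any bounded Lipschitz map satisfying (N).

\subsection{Stochastic 2D Navier-Stokes equations}

Let $\mathcal O\subset\R^2$ be a smooth bounded domain. Let $H_1$ and $V_1$ be the usual divergence free subspaces of $L^2$ and $H_0^1$, and let $H_2=L^2(\mathcal O)$, $V_2=H_0^1(\mathcal O)$. Given a viscosity $\nu_0>0$, a force $g\in H_1$ and $L\in L(H_2,H_1)$, consider, after the Leray projection,
\begin{equation}\label{ns}
\left\{\begin{aligned}
dX&=[\nu_0\Delta X-(X\cdot\nabla)X+g+LY]dt+\sqrt\eps\,G_1(X)dW,\\
dY&=\alpha^{-1}(\Delta Y-L^*X)dt+\alpha^{-1/2}G_2dW.
\end{aligned}\right.
\end{equation}
Here $\bar F_1=L\Delta^{-1}L^*$. The choice $L=0$ gives the ordinary Navier-Stokes equations.

\begin{theorem}
For all $\nu_0$ and $g$, Theorem \ref{t1}(i) applies to \eqref{ns}. If every ergodic measure of the averaged equation has at most two zero Lyapunov exponents, then $\nu^\eps$ satisfies the LDP with rate function \eqref{tree}.
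\end{theorem}
\begin{proof}
Ladyzhenskaya's inequality gives (A2) and (A3) with $\beta=1$. Hypothesis \ref{h2} is immediate. The coupling terms cancel in (D) with $a=1$. Smoothness of $\Phi$ and backward uniqueness for the linearized equation are classical \cite{CF,Te}, and the bounded linear term $\bar F_1$ does not affect their proofs.
\end{proof}

The spectral condition is automatic if the three largest exponents of each ergodic measure have a negative sum. It also allows any number of positive exponents. We do not claim that it holds for every force.

\subsection{Stochastic reaction-diffusion equations}

Let $H_i=L^2(0,1)$, $V_i=H^1_0(0,1)$, $A(u)=u''$ and $F_2(u,y)=y''$. Let $F_1(u,y)(\xi)=h(\xi,u(\xi),y(\xi))$, where $h$ is bounded with bounded derivatives up to order two.

\begin{theorem}
For every such $h$, the measures $\nu^\eps$ satisfy the LDP with rate function \eqref{tree}.
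\end{theorem}
\begin{proof}
Hypotheses \ref{h1}, \ref{h2} and (D) are clear. The averaged equation is $\dot u=u''+\bar h(\xi,u)$, where $\bar h$ has two bounded derivatives in $u$. Since $L^1\subset V_1^*$, the energy estimate shows that $D\Phi$ exists and is Lipschitz. It is injective by backward uniqueness. The averaged equation is a gradient flow, so its ergodic measures are point masses at equilibria. The linearization at an equilibrium is a Sturm-Liouville operator, whose eigenvalues are simple.
\end{proof}

The set of equilibria may be infinite here, and the stochastic system need not be reversible.

\subsection{Stochastic Lorenz system}

Let $H_1=V_1=\R^3$, $H_2=\{0\}$ and $G_1=\mathrm{Id}$, and let $A$ be the Lorenz vector field with arbitrary positive parameters. After the usual shift of the third coordinate, its quadratic part conserves energy and (D) holds. The divergence of $A$ is a negative constant, so the three exponents cannot all vanish. Theorem \ref{t2} therefore gives the LDP for all parameter values.

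\section{Skeleton equation and stochastic control problem}

\subsection{Skeleton equation and quasi-potential}

It\^o's formula for $|Y^u_t|^2$ gives $\frac1t\E\int_0^t2\la F_2(u,Y^u_s),Y_s^u\ra ds\ge-\|G_2\|_{L_2}^2$. Averaging (D) along $Y^u$ and using \eqref{erg}, we get
\[2\la A(u)+\bar F_1(u),u\ra\le K_1-\theta\|u\|^2,\qquad K_1=K+a\|G_2\|^2_{L_2}.\]
Hence solutions of \eqref{skel} satisfy
\begin{equation}\label{en}
\frac d{dt}|\psi|^2\le K_1-\frac\theta2\|\psi\|^2+C|\phi|^2,\qquad
|\psi_t|^2\le e^{-\theta t/2}|\psi_0|^2+\frac{2K_1}\theta+C\int_0^t|\phi|^2ds.
\end{equation}
Let $\psi'$ be a second solution, with control $\phi'$, and put $w=\psi'-\psi$ and $K_2=1+2\,\mathrm{Lip}(\bar F_1)$. Then
\begin{equation}\label{diff}
\frac d{dt}|w|^2\le-\theta\|w\|^2+\big(\rho(\psi)+K_2+C|\phi'|^2\big)|w|^2+2\la G_1(\psi)(\phi'-\phi),w\ra .
\end{equation}

\begin{lemma}\label{basic}
(a) The map $x\mapsto\psi^{x,\phi}\in C([0,T];H_1)$ is Lipschitz on bounded sets, uniformly in $\phi\in S_M$.

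(b) If $x_n\to x$ and $\phi_n\rightharpoonup\phi$, then $\psi^{x_n,\phi_n}\to\psi^{x,\phi}$ in $C([0,T];H_1)$.

(c) The set $\{\psi_1^{x,\phi}:|x|\le R,\ \phi\in S_M\}$ is precompact.
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{en}, \eqref{diff} and Gronwall's lemma. By \eqref{en} and (A3), solutions with bounded data and controls are bounded in $L^2(0,T;V_1)\cap W^{1,2}(0,T;V_1^*)$. They are therefore precompact in $L^2(0,T;H_1)$. In (b) we have $G_1(\psi)(\phi_n-\phi)\rightharpoonup0$ in this space, so the time integral of the last term in \eqref{diff} tends to zero uniformly. Gronwall's lemma gives (b). In (c), every sequence of solutions has a subsequence converging at some time $s<1$. Apply (b) from that time on.
\end{proof}

A \emph{broken path} is a right continuous solution of \eqref{skel} which may jump by $d_j\ge0$ in norm at the integer times $j\ge1$. The next lemma uses determining modes \cite{FP}.

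\begin{lemma}\label{track}
Let $\psi$ be a broken path on $[0,T]$ with control $\phi$. Suppose $|\psi_0|\le R$ and $\int|\phi|^2dt+\sum_{j\ge1}d_j^2\le M$. Let $x\in H_1$ and $d_0=|x-\psi_0|$. Then there is a control $\phi'$ such that
\[
|\psi^{x,\phi'}_t-\psi_t|\le C\sum_{0\le j\le t}e^{-(t-j)}d_j,\qquad\int_0^T|\phi'-\phi|^2dt\le C\sum_{j\ge0}d_j^2 .
\]
The constant $C$ depends on $R$ and $M$, but not on $T$.
\end{lemma}
\begin{proof}
By \eqref{en}, $|\psi_t|\le C$. Between jumps, $\ell=(1+|\psi|^2)^{\beta+1}$ satisfies
\[\dot\ell\le c_1-c_0\rho(\psi)+C|\phi|^2,\]
where $c_0,c_1>0$ depend only on $K,K_1,\theta,\beta$. The jump of $\ell$ at time $j$ is at most $Cd_j\le c_0+C'd_j^2$. Hence
\[\int_s^t\rho(\psi_r)dr\le(c_1/c_0+1)(t-s)+C.\]
Put $\Lambda=c_1/c_0+K_2+3$. By compactness of $V_1\subset H_1$ there is $N_0$ such that
\[\Lambda|w-\Pi_Nw|^2\le\theta\|w\|^2\qquad\text{for all }N\ge N_0,\ w\in V_1.\]
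This is the number in (N).

Solve \eqref{skel} from $x$ with the additional drift $-\Lambda\Pi_N(\psi'-\psi)$. The resulting equation is again of skeleton type. Its solution is $\psi'=\psi^{x,\phi'}$ with $\phi'=\phi-\Lambda\Xi(\psi')(\psi'-\psi)$. Between jumps, $w=\psi'-\psi$ satisfies
\[\frac d{dt}|w|^2\le\big(\rho(\psi)+K_2+C|\phi|^2-\Lambda\big)|w|^2,\]
and $|w|$ jumps by at most $d_j$. This gives the first estimate. The second follows from the first by Young's convolution inequality.
\end{proof}

\begin{lemma}\label{qp}
(a) $Q$ satisfies the triangle inequality and is lower semicontinuous on $H_1\times H_1$.

(b) $\cR$ is compact and contains all $\omega$-limit sets of the averaged flow. If $x\in\cR$ and $t\geq0$, then $\Phi_tx\in\cR$ and it lies in the class of $x$.

(c) For $x,y\in\cR$ we have $Q(x,y)\le C|x-y|^2$. In particular $Q$ is continuous on $\cR\times\cR$.

(d) If $x_0,x_n\in\cR$ and $\Sigma=\sum_{j=1}^n|\Phi x_{j-1}-x_j|^2\le M$, then $Q(x_0,x_n)\le C_M\Sigma$.
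\end{lemma}
\begin{proof}
(a) The triangle inequality follows by concatenating controls and using Lemma \ref{basic}(a). Let $x_n\to x$ and $y_n\to y$. Take an almost optimal path for $Q(x_n,y_n)$ and track it from $x$ by Lemma \ref{track}. This gives $Q(x,y)\le\liminf Q(x_n,y_n)$.

(b) Let $x\in\cR$. By concatenation there are \emph{loops} at $x$: paths from $x$ with arbitrarily small action, arbitrarily long duration and endpoint arbitrarily close to $x$. Thus $\cR$ is bounded by \eqref{en}, precompact by Lemma \ref{basic}(c), and closed by (a). If $\Phi_{t_n}z\to x$ and $t_{n+1}\ge t_n+1$, then $Q(\Phi_{t_n}z,\Phi_{t_{n+1}}z)=0$, so $x\in\cR$ by (a).

Appending free motion to the loops gives $Q(x,\Phi_tx)=0$. Deleting their part before time $t$, and using (a) and Lemma \ref{basic}(b), gives $Q(\Phi_tx,x)=0$.

(c) Starting from $x$, track a loop at $y$. As its duration grows and its action tends to zero, the final error vanishes and the cost is at most $C|x-y|^2+o(1)$.

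(d) Argue in the same way with the broken path that moves freely, jumps to $x_j$ at time $j\le n$, and then follows a loop at $x_n$.
\end{proof}

\subsection{Stochastic control problem}

Assume from now on that $\alpha\le\eps\le1$. For a predictable control $\phi$, replace $dW$ in \eqref{sys} by $dW+\eps^{-1/2}\phi\,dt$. Put $\cE(x,y)=|x|^2+a\alpha|y|^2$. By It\^o's formula and (D), the controlled system satisfies
\begin{equation}\label{ito}
d\cE\le\Big[C+C|\phi|^2-\frac\theta2(\|X\|^2+|Y|^2)\Big]dt+d\mathcal M,\qquad d[\mathcal M]\le C\eps(|X|^2+|Y|^2)dt,
\end{equation}
where $\mathcal M$ is a continuous local martingale.

\begin{lemma}\label{mom}
There are $\eta,C>0$ such that $\hat\nu^\eps(\cE>R)\le e^{(C-\eta R)/\eps}$ for all $R$ and $\eps$.
\end{lemma}
\begin{proof}
Take $\phi=0$ and $\Psi=e^{\eta\cE/\eps}$. For small $\eta$, \eqref{ito} shows that the drift of $\Psi$ is at most
\[\eta\eps^{-1}\Psi(C-c\cE)\le-\Psi+e^{C'/\eps}.\]
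Hence $\E_z\Psi(X_t,Y_t)\le e^{-t}\Psi(z)+e^{C'/\eps}$. Invariance and Jensen's inequality give
\[\int(\Psi\wedge n)\,d\hat\nu^\eps\le\int\big(e^{-t}\Psi+e^{C'/\eps}\big)\wedge n\,d\hat\nu^\eps.\]
Let $t\to\infty$ and then $n\to\infty$, and apply Chebyshev's inequality.
\end{proof}

We need the finite time result of \cite{HLL} uniformly on $\{\cE\le R\}$, where $|y|$ may be of order $\alpha^{-1/2}$. For a bounded Lipschitz function $g$ on $C([0,T];H_1)$, put
\[\mathcal L_g(x)=\inf\{J_T(\psi)+g(\psi):\psi_0=x\}.\]
This function is bounded, and it is continuous by Lemma \ref{basic}(a).

\begin{lemma}\label{unif}
For every $R$,
\[\lim_{\eps\to0}\ \sup_{\cE(x,y)\le R}\Big|\eps\log\E_{x,y}e^{-g(X)/\eps}+\mathcal L_g(x)\Big|=0.\]
\end{lemma}
\begin{proof}
By \cite[Theorem 3.6]{BD}, $-\eps\log\E e^{-g(X)/\eps}$ is the infimum of $\E[\frac12\int|\phi|^2dt+g(X)]$ over the controlled processes. Restricting to $S_M$-valued controls causes an error that vanishes uniformly as $M\to\infty$. So fix $\eps\to0$, initial data with $\cE\le R$, and predictable $S_M$-valued controls, all depending on $\eps$. It suffices to prove that $w=X-\psi^{x,\phi}$ tends to zero in $C([0,T];H_1)$ in probability.

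By \eqref{ito}, the quantities $\sup_t\cE$ and $\int_0^T(\|X\|^2+|Y|^2)dt$ are bounded in $L^1(\Omega)$. By (A3) and \cite[Lemma 2.1, Theorem 2.1]{FG}, $X$ and $w$ are tight in $L^2(0,T;H_1)$. The process $r=F_1(X,Y)-\bar F_1(X)$ is bounded in $L^2(\Omega\times[0,T];H_1)$. We claim that
\begin{equation}\label{av}
\sup_{t\le T}\Big|\int_0^tr_sds\Big|\to0\quad\text{in probability}.
\end{equation}

We use Khasminskii's discretization. Fix $\Delta>0$ with $T/\Delta$ an integer. On the block $[j\Delta,(j+1)\Delta)$, $j\ge1$, let $\xi$ be the average of $X$ over the preceding block. Let $\hat Y$ solve the uncontrolled fast equation on this block, with $X$ replaced by $\xi$ and $\hat Y_{j\Delta}=0$. The noise cancels in $Y-\hat Y$, and (H2) gives
\[
\frac d{dt}|Y-\hat Y|\le-\frac\kappa{2\alpha}|Y-\hat Y|+\frac K\alpha|X-\xi|+\frac{C|\phi|}{\sqrt{\alpha\eps}}.
\]
Integrating over the block, we obtain
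\[
\int|Y-\hat Y|dt\le C\Big(\alpha|Y_{j\Delta}|+\int|X-\xi|dt+\sqrt{\alpha/\eps}\Big),
\]
and $\alpha|Y_{j\Delta}|\le C\sqrt{\alpha\sup_t\cE}\to0$ in probability. Conditioning at time $j\Delta$ and using \eqref{erg}, the integral of $F_1(\xi,\hat Y)-\bar F_1(\xi)$ over the block tends to zero in $L^2(\Omega)$. For fixed $\Delta$ we conclude that
\[
\sup_{t\le T}\Big|\int_0^tr_sds\Big|\le C\int_\Delta^T|X-\xi|dt+2\sqrt\Delta\,|r|_{L^2(0,T;H_1)}+o(1).
\]
The middle term covers the first block and the last incomplete one. By tightness of $X$, the first term tends to zero in probability as $\Delta\to0$, uniformly in $\eps$. This proves \eqref{av}.

A compact subset of $L^2(0,T;H_1)$ is uniformly approximated by finitely many step functions. Hence \eqref{av} and tightness of $w$ give $\sup_t|\int_0^t\la r,w\ra ds|\to0$ in probability. Finally, with $\psi=\psi^{x,\phi}$,
\[
|w_t|^2\le\int_0^t\big(\rho(\psi)+K_2+C|\phi|^2\big)|w|^2ds+2\int_0^t\la r,w\ra ds+C\eps+2\sqrt\eps\int_0^t\la w,G_1(X)dW\ra .
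\]
The last three terms tend to zero uniformly in $t$, in probability. The coefficient in the first integral is bounded in $L^1(0,T)$ by a constant. Gronwall's lemma completes the proof.
\end{proof}

\section{Proof of main results}

\subsection{Flux balance}

Let $X$ now be the slow part of the stationary solution with law $\hat\nu^\eps$, defined for all $t\in\R$.

\begin{lemma}\label{sub}
Every sequence $\eps_n\to0$ has a subsequence along which $\nu^\eps$ satisfies the LDP with a good rate function $I$. Along it, for each $T$, the process $X$ satisfies the LDP on $C([0,T];H_1)$ with the good rate function $I(\psi_0)+J_T(\psi)$. Moreover,
\begin{equation}\label{dp}
I(y)=\min\{I(\psi_0)+J_T(\psi):\psi_T=y\}.
\end{equation}
\end{lemma}
\begin{proof}
Given $M$, choose $R$ by Lemma \ref{mom} so that $\hat\nu^\eps(\cE>R)\le e^{-M/\eps}$. Let $\mathcal K$ be the closure of $\{\psi_1:|\psi_0|^2\le R,\ J_1(\psi)\le M\}$, which is compact. For $g(\psi)=M(1-\dist(\psi_1,\mathcal K)/\delta)_+$ we have $\mathcal L_g(x)\ge M$ when $|x|^2\le R$. Lemma \ref{unif} and stationarity give
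\[\limsup_{\eps\to0}\eps\log\nu^\eps\big(\dist(\cdot,\mathcal K)\ge\delta\big)\le-M\qquad\text{for every }\delta>0.\]
So $\nu^{\eps_n}$ is exponentially tight, and a subsequence satisfies the LDP with a good rate function \cite[Lemma 3.3, Theorem 3.7]{FK}.

For bounded Lipschitz $g$, Lemmas \ref{mom} and \ref{unif} and Varadhan's lemma yield
\[-\eps\log\E e^{-g(X)/\eps}\to\inf_x\big(I(x)+\mathcal L_g(x)\big).\]
The function $I(\psi_0)+J_T(\psi)$ has compact sublevel sets by Lemma \ref{basic}(b). The path LDP follows from \cite[Corollary 1.2.5]{DE}. Since $X_T$ has law $\nu^\eps$, the contraction principle gives \eqref{dp}.
\end{proof}

By \eqref{dp} and lower semicontinuity of $I$,
\begin{equation}\label{dom}
I(\psi_t)\le I(\psi_0)+J_t(\psi),\qquad I(y)\le I(x)+Q(x,y).
\end{equation}

\begin{lemma}\label{visit}
Given $M,\delta>0$, there is $T_0$ such that every path with $I(\psi_0)+J_{T_0}(\psi)\le M$ satisfies $\dist(\psi_t,\cR)<\delta$ for some $t\le T_0$.
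\end{lemma}
\begin{proof}
Otherwise there are such paths of length $n^2$ which stay at distance at least $\delta$ from $\cR$. By \eqref{dom} they lie in the compact set $\{I\le M\}$. Each has a piece of length $n$ with action at most $M/n$. By Lemma \ref{basic}(b), a subsequence of these pieces converges to an orbit of $\Phi_t$ that stays at distance at least $\delta$ from $\cR$. This contradicts Lemma \ref{qp}(b).
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}(i).}
{\bf Step 1: the representation.} One inequality in \eqref{rep} is \eqref{dom}. For the other, let $I(y)<\infty$ and take a minimizer in \eqref{dp} with $T=T_0+1$. By Lemma \ref{visit} it passes through a point $z$ with $\dist(z,\cR)<\delta$ and $I(z)+Q(z,y)\le I(y)$. Let $\delta\to0$ and use lower semicontinuity. This proves \eqref{rep}. It follows that $\min_\cR I=0$, and $I$ is finite on $\cR$ by \eqref{dom}.

{\bf Step 2: the balance.} Write $m_{12}$ and $m_{21}$ for the left and right sides of \eqref{bal} with $i=I$. Take $\delta<1$ so small that the closed $\delta$-neighbourhoods $N_1,N_2$ of $\cR_1,\cR_2$ are disjoint. Let $L_t\in\{1,2\}$ be the index of the last of these sets visited by $X$ up to time $t$, and put $L_t=0$ if there was no visit. The process $L$ is stationary. Therefore, for every $T$,
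\begin{equation}\label{flux}
\PP(X_0\in N_1,\,X_T\in N_2)\le\PP(L_0=1,\,L_T\ne1)=\PP(L_0\ne1,\,L_T=1).
\end{equation}
Choose $T$ and a path $\psi$ from $\cR_1$ to the interior of $N_2$ with $I(\psi_0)+J_T(\psi)\le m_{12}+\delta$. By Lemma \ref{sub}, the left side of \eqref{flux} is at least $\exp(-(m_{12}+\delta+o(1))/\eps)$.

Take $T_0$ from Lemma \ref{visit} with $M=m_{12}+1$. The last event in \eqref{flux} is contained in the union of two closed sets of paths on $[-T_0,T]$:
\begin{gather*}
E_1=\{\dist(\psi_t,\cR)\ge\delta\text{ for all }t\in[-T_0,0]\},\\
E_2=\{\psi_s\in N_2,\ \psi_t\in N_1\text{ for some }s\le0\le t\}.
\end{gather*}
The rate function is at least $M$ on $E_1$. By the upper bound, $E_2$ must contain a path with rate at most $m_{12}+\delta$. Continue this path freely for one time unit after time $t$. By \eqref{dom},
\[I(\psi_s)+Q(\psi_s,\Phi\psi_t)\le m_{12}+\delta.\]
Letting $\delta\to0$, we obtain $y\in\cR_2$ and $x\in\cR_1$ with $I(y)+Q(y,\Phi x)\le m_{12}$. Since $Q(\Phi x,x)=0$, this gives $m_{21}\le m_{12}$. The reverse inequality follows by symmetry. \hfill$\Box$

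\subsection{Identification of the rate function}

\noindent{\bf Proof of Theorem \ref{t1}(ii).}
Let $i$ and $i'$ be balanced and put $f=i-i'$. Then $|f(x)-f(y)|\le Q(x,y)+Q(y,x)$. So $f$ is continuous, and $f(\cR)$ is a compact null set by (Z).

If $f$ is not constant, some $c\in(\min f,\max f)$ is not a value of $f$. The compact sets $\cR_1=\{f<c\}$ and $\cR_2=\{f>c\}$ then partition $\cR$. With the notation of Step 2 above,
\[m_{12}(i)<m_{12}(i')+c=m_{21}(i')+c<m_{21}(i).\]
This contradicts \eqref{bal}. Thus $f$ is constant, and it vanishes because both minima are zero. By part (i), all subsequential rate functions coincide, so the full LDP holds.

It remains to prove \eqref{tree}. Consider the Markov chain on $D$ with jump rates $e^{-Q(x,y)/\eps}$. By the tree formula \cite[Chapter 6, Lemma 3.1]{FW}, its invariant weights are $e^{-(i_D+o(1))/\eps}$. The stationarity equation at a point gives $i_D(y)\le i_D(x)+Q(x,y)$ on $D$. Equality of the two fluxes across a cut gives \eqref{bal} for every partition of $D$.

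The functions $\min_{x\in D}(i_D(x)+Q(x,\cdot))$ extend $i_D$ to $\cR$. They are bounded and equicontinuous by Lemma \ref{qp}(c). As $D\to\cR$, every uniform limit point is balanced and therefore equals $I|_\cR$. Now \eqref{tree} follows from \eqref{rep} and $|Q(x,y)-Q(x',y)|\le C|x-x'|^2$ for $x,x'\in\cR$; the latter two values of $Q$ are finite or infinite together. \hfill$\Box$

\subsection{A Sard theorem for the recurrent set}

\noindent{\bf Proof of Theorem \ref{t2}.}
Classes are compact and forward invariant, so each carries an ergodic measure. The last assertion therefore follows from the first.

Let $f$ be as in (Z). By Lemma \ref{qp}, $f$ is constant on classes, $f\circ\Phi_t=f$, and
\begin{equation}\label{flat}
|f(x)-f(y)|\le C|x-y|^2,\qquad x,y\in\cR.
\end{equation}

{\bf Step 1: fixed points.} Let
\[E=\{x\in\cR:\Phi x=x,\ \dim\ker(\mathrm{Id}-D\Phi(x))\le2\}.\]
We show that $f(E)$ is null. Take $x,y\in E$ with $0<r=|x-y|\le1$. By (S), $|\Phi z-z|\le Cr^{1+\vartheta}$ on the segment $[x,y]$. Divide it into $\lceil r^{-\vartheta}\rceil$ equal pieces. Lemma \ref{qp}(d) gives
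\[|f(x)-f(y)|\le Q(x,y)+Q(y,x)\le Cr^{2+\vartheta}.\]

For $x\in E$ the operator $\mathrm{Id}-D\Phi(x)$ is Fredholm. If $\Pi$ is the orthogonal projection onto its kernel, then $|w|\le C(|\Pi w|+|w-D\Phi(x)w|)$. When $w$ is the difference of two fixed points close to $x$, the last term is $o(|w|)$. So $\Pi$ is bi-Lipschitz on $E$ near $x$. Hence $E$ has Hausdorff dimension at most $2$, and $f(E)$ has dimension at most $2/(2+\vartheta)<1$.

{\bf Step 2: an invariant measure.} Suppose that $f(\cR)$ has positive measure. For almost every $c\in f(\cR)$, the set $\{f=c\}$ carries a mildly degenerate ergodic measure $m_c$. By Step 1 we may assume $c\notin f(E)$. Then $m_c$ gives no mass to fixed points, since otherwise it would be a point mass at a point of $E$.

The mildly degenerate ergodic measures form a Borel set, because partial sums of Lyapunov exponents are upper semicontinuous in the measure. By the Jankov-von Neumann theorem \cite[Theorem 18.1]{Ke} we can choose $c\mapsto m_c$ measurably. Let $m$ be the average of $m_c$ over $c\in f(\cR)$. Under $m$, the function $f$ has a bounded density.

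Let $\Omega$ be the compact space of two-sided orbits $\omega=(x_n)$ of $\Phi$ in $\cR$. Lift $m$ to a shift invariant measure on $\Omega$, and put $\mathcal K=\{x_0:\omega\in\Omega\}$. Since $\Phi\mathcal K=\mathcal K$ and $D\Phi$ is compact, $\mathcal K$ has finite box dimension \cite{Ma2}. We also have, for $x\in\mathcal K$, $s\in[0,1]$ and integers $l\ge1$,
\begin{equation}\label{time}
|\Phi_sx-x|\le C\sqrt s,\qquad|\Phi x-x|\le Cl\,|\Phi_{1/l}x-x|.
\end{equation}
The second bound follows by telescoping and Lemma \ref{basic}(a). For the first, let $\psi$ be a bounded complete orbit with $\psi_0=x$. It is bounded in $L^2(-1,1;V_1)\cap W^{1,2}(-1,1;V_1^*)$, so $\int_{-1}^0|\psi_{t+s}-\psi_t|^2dt\le Cs$. By Lemma \ref{basic}(a), $|\psi_s-\psi_0|\le C|\psi_{t+s}-\psi_t|$ for $t\in[-1,0]$, and the bound follows.

{\bf Step 3: cones.} We apply the multiplicative ergodic theorem for compact injective cocycles \cite{LL}. It gives, $m$-almost everywhere, a measurable invariant splitting $H_1=E^u\oplus E^c\oplus E^s$ into the parts with positive, zero and negative exponents. Here $\dim E^c\le2$.

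Choose $\chi>0$, $\ell\ge1$ and $B\subset\Omega$ with $m(B)>0$ such that the following hold on $B$. The three projections have norm at most $\ell$, and $|\Phi x_0-x_0|\ge1/\ell$. For all $n\ge1$ and unit vectors $v$,
\[
|D\Phi^n(x_0)v|\ \begin{cases}\ge\ell^{-1}e^{3\chi n},&v\in E^u,\\ \in[\ell^{-1}e^{-\chi n},\ \ell e^{\chi n}],&v\in E^c,\\ \le\ell e^{-3\chi n},&v\in E^s.\end{cases}
\]
Fix $n_0$ with $e^{\chi n_0}\ge12\ell$. Let $\tau\ge n_0$ be the time of the $n_0$-th return to $B$, and let $\Theta:B\to B$ be the shift by $\tau$. It is invertible and preserves $m_B=m(\cdot\,|B)$, and $\tau$ is integrable by Kac's lemma. For $\omega\in B$ put $|w|_\omega=\max(|w^u|,|w^c|,|w^s|)$. Then $|w|/3\le|w|_\omega\le\ell|w|$.

By (S) and the chain rule there is $\varkappa>0$ with the following property. If $x\in\cR$, $n\geq1$, and $y,z$ are within $2e^{-\varkappa n}$ of $x$, then
\[|\Phi^ny-\Phi^nz-D\Phi^n(x)(y-z)|\le e^{-3\chi n}|y-z|.\]
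Take $x=x_0$ and $n=\tau(\omega)$. Put $w=y-z$, $w'=\Phi^\tau y-\Phi^\tau z$ and $\zeta=e^{2\chi\tau}$. The linear part multiplies $|w^u|$ by at least $4\zeta$, $|w^c|$ by a factor in $[1/\zeta,\zeta]$, and $|w^s|$ by at most $1/(4\zeta)$. The error in each component is at most $|w|_\omega/(4\zeta)$. It follows that
\begin{align*}
|w|_\omega=|w^u|\ &\Longrightarrow\ |w'|_{\Theta\omega}=|w'^u|\ge2|w|_\omega,\\
|w'|_{\Theta\omega}=|w'^s|\ &\Longrightarrow\ |w|_\omega=|w^s|\ge2|w'|_{\Theta\omega}.
\end{align*}
For the second implication, note that $|w'^s|\le|w|_\omega/(2\zeta)$. If the unstable or central component of $w\neq0$ were the largest, we would have $|w'|_{\Theta\omega}\ge3|w|_\omega/(4\zeta)$.

Let $t_j$ be the time corresponding to $\Theta^j\omega$, and let $\tau_j=\tau(\Theta^j\omega)$. Say that $\omega'\in\Omega$ \emph{$k$-shadows} $\omega$ if $|x'_{t_j}-x_{t_j}|\le2e^{-\varkappa\tau_j}$ for $|j|\le k$. Iterate the two implications forwards and backwards, and recall that $\cR$ is bounded. If $\omega'$ and $\omega''$ both $k$-shadow $\omega$, then $w=x_0'-x_0''$ satisfies
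\begin{equation}\label{cone}
|w|\le3\max\big(|w^c|,\,C_02^{-k}\big).
\end{equation}

{\bf Step 4: counting values.} Partition $B$ according to the value of $\tau$. On $\{\tau=n\}$, partition further by cutting $\mathcal K$ into at most $e^{Cn}$ Borel sets of diameter at most $e^{-\varkappa n}$. Since $\tau$ is integrable, the resulting partition $\cP$ has finite entropy. This construction goes back to \cite{Ma1}. Put $\cP_k=\bigvee_{|j|\le k}\Theta^{-j}\cP$.

Fix $\eta>0$ with $2\varkappa\eta<\log2$. Call an atom of $\cP_k$ \emph{regular} if $\tau_j\le\eta k$ on it for all $|j|\le k$. The other atoms have total measure at most $(2k+1)m_B(\tau>\eta k)$, which tends to zero.

Let $P$ be a regular atom and fix $\omega\in P$. Put $r=4C_02^{-k}$ and $s_k=1/\lceil C_1e^{2\varkappa\eta k}\rceil$, with $C_1$ large. For $\omega'\in P$ and $0\le s\le s_k$, the orbit $(\Phi_sx'_n)_n$ $k$-shadows $\omega$, by the first bound in \eqref{time}. Consider the arcs
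\[\{\Phi_sx_0':0\le s\le s_k\},\qquad\omega'\in P.\]
By \eqref{cone}, an $r$-separated subset of their union projects to an $r/3$-separated subset of a bounded part of $E^c$. It therefore has at most $Cr^{-2}$ points.

Each arc is connected and has diameter at least $cs_k$, by the second bound in \eqref{time}. So it contains at least $cs_k/r$ points that are $r$-separated. The function $f$ is constant on each arc. By \eqref{flat}, arcs whose values differ by more than $Cr^2$ are more than $r$ apart. Hence $f(x_0')$, $\omega'\in P$, takes at most $C/(rs_k)$ values that are $Cr^2$-separated. The random variable $\xi_k=\lfloor4^kf(x_0)\rfloor$ thus takes at most $C2^ke^{2\varkappa\eta k}$ values on $P$. On any atom it takes at most $C4^k$ values.

{\bf Step 5: entropy.} Let $\mathsf H$ denote Shannon entropy with respect to $m_B$. Step 4 gives
\[\mathsf H(\xi_k\mid\cP_k)\le k\log2+2\varkappa\eta k+o(k).\]
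Since $f(x_0)$ has a bounded density, $\mathsf H(\xi_k)\ge2k\log2-C$.

On the other hand, the $\sigma$-algebra generated by $f(x_0)$ consists of $\Theta$-invariant sets. Conditioning on such sets does not change the entropy rate, by the ergodic decomposition of entropy. So $\mathsf H(\cP_k)$ and $\mathsf H(\cP_k\mid f)$ both equal $(2k+1)h(\Theta,\cP)+o(k)$. Therefore
\[
\mathsf H(\xi_k)-\mathsf H(\xi_k\mid\cP_k)=\mathsf H(\cP_k)-\mathsf H(\cP_k\mid\xi_k)\le\mathsf H(\cP_k)-\mathsf H(\cP_k\mid f)=o(k).
\]
These three estimates give $\log2\le2\varkappa\eta$, a contradiction. Hence $f(\cR)$ is null and (Z) holds. Theorem \ref{t1}(ii) completes the proof. \hfill$\Box$

\subsection{Failure of the large deviation principle}

\noindent{\bf Proof of Theorem \ref{t3}.}
We construct a drift that looks like one gradient field at some distances from a Whitney arc, and like a different one at other distances.

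{\bf Step 1: the arc.} Write $x=(t,y)\in\R\times\R^{n-1}$, and let $B$ be the closed unit ball. Since $k+1+\vartheta<n$, for small $\lambda$ we can find $q\ge\lambda^{-(k+1+\vartheta)}$ similarities $\varphi_i(x)=c_i+\lambda x$ such that the balls $\varphi_i(B)$ are disjoint and lie in $\operatorname{int}B$. Choose also maps
\[\varphi_i'(t,y)=(t_i+\lambda't,\ q^{-1/2}y),\qquad t_1<\dots<t_q,\quad\lambda'>0,\]
such that the ellipsoids $\varphi_i'(B)$ are disjoint and lie in $\operatorname{int}B$. Let $\mathcal C$ and $\mathcal C'$ be the Cantor sets generated by the two families.

By the disc theorem \cite[Chapter 8]{Hi}, there is a diffeomorphism $\Psi_1$ of $\R^n$, equal to the identity outside a compact subset of $\operatorname{int}B$, with $\Psi_1\circ\varphi_i'=\varphi_i$ near $B$. Define $\Psi=\Psi_1$ outside $\bigcup_i\varphi_i'(B)$, and extend it by the rule $\Psi\circ\varphi_i'=\varphi_i\circ\Psi$ on $B$. Then $\Psi$ is a homeomorphism of $\R^n$, and a diffeomorphism from $\R^n\setminus\mathcal C'$ onto $\R^n\setminus\mathcal C$. Put $\Gamma_0=[-2,2]\times\{0\}$ and $\Gamma=\Psi(\Gamma_0)$.

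Let $v\ge0$ be smooth and convex, with zero set $[-2,2]$ and with $v(t)-t^2$ constant for large $|t|$. Define $P=(|y|^2+v(t))\circ\Psi^{-1}$. Then $\{P=0\}=\Gamma$ and $\nabla P\ne0$ off $\Gamma$. Moreover $P\circ\varphi_i=P/q$ on $B$.

Next, take $g\in C_c^\infty(\R^n)$ equal to $0$ near $[-2,-1]\times\{0\}$ and to $1$ near $[1,2]\times\{0\}$. Outside the ellipsoids choose a smooth function $f_0$ with these properties:
\begin{itemize}
\item $f_0=g$ outside $B$ and near $\partial B$;
\item $f_0=(i-1+g\circ\varphi_i'^{-1})/q$ near $\partial\varphi_i'(B)$;
\item $f_0=i/q$ near the $i$-th of the remaining segments of $\Gamma_0\cap B$, numbered $0,\dots,q$ from the left.
\end{itemize}
These requirements are compatible. Extend $f_0$ by $f_0\circ\varphi_i'=(i-1+f_0)/q$ on $B$, and by continuity to $\mathcal C'$. Put $f=\delta f_0\circ\Psi^{-1}$. This function is nondecreasing along $\Gamma$ and locally constant near $\Gamma\setminus\mathcal C$. It equals $\delta$ near the endpoint $p=(2,0)$ and $0$ near the other endpoint.

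The sets $\varphi_{i_1}\circ\dots\circ\varphi_{i_j}(B\setminus\bigcup_i\operatorname{int}\varphi_i(B))$ are at distance of order $\lambda^j$ from $\mathcal C$. On such a set, $P$ and $f$ are copies of fixed smooth functions, rescaled by $\lambda^j$ in space and by $q^{-j}$ in value, up to an additive constant in $f$. Their derivatives of order $l\geq1$ are therefore $O(\dist(\cdot,\mathcal C)^{k+1+\vartheta-l})$. Hence $P,f\in C^{k+1,\vartheta}_{loc}$ and both gradients vanish on $\Gamma$. By self-similarity and compactness we can fix $\delta>0$ so small that
\[|\nabla f|\le|\nabla P|/10\qquad\text{everywhere}.\]

Let $s:\R\to[0,1]$ be a smooth function which takes the values $0$ and $1$, except on disjoint unit intervals where it switches between them by a fixed profile. Set
\[b_s=-\nabla P-s(\log P)\nabla f,\qquad b_s=0\text{ on }\Gamma.\]
On the support of $\nabla f$ in a set of generation $j$, $P$ is comparable to $q^{-j}$. The same scaling therefore gives $b_s\in C^{k,\vartheta}_{loc}$. Also $b_s$ is Lipschitz, and $b_s(x)+2x$ is bounded uniformly in $s$. Let $\nu_s^\eps$ be the unique invariant law of the diffusion with drift $b_s$.

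{\bf Step 2: eventually constant $s$.} Suppose $s(\log P)=\sigma\in\{0,1\}$ for $P\le p_0$, where $p_0>0$. Write
\[\mathsf U=P+\sigma f,\qquad b_s=-\nabla\mathsf U+e,\qquad\pi^\eps(dx)=Z_\eps^{-1}e^{-2\mathsf U/\eps}dx.\]
Then $e=0$ on $\{P\le p_0\}$ and $|e|\le|\nabla\mathsf U|/9$. We claim that $h=d\nu_s^\eps/d\pi^\eps$ satisfies
\begin{equation}\label{chi}
\int(h-1)^2d\pi^\eps\le e^{-c/\eps}\qquad\text{for some $c>0$ and all small }\eps.
\end{equation}
In the rest of this step, integrals are taken with respect to $\pi^\eps$ unless stated otherwise.

The drift is a bounded perturbation of $-2x$, so the density of $\nu_s^\eps$ with respect to the corresponding Gaussian measure lies in its Sobolev space $W^{1,2}$ \cite{Sh}. The function $\mathsf U-|x|^2$ and its gradient are bounded. Hence $h\in W^{1,2}(\pi^\eps)$, and invariance reads
\begin{equation}\label{weak}
\frac\eps2\int\nabla h\cdot\nabla\varphi=\int h\,e\cdot\nabla\varphi,\qquad\varphi\in W^{1,2}(\pi^\eps).
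\end{equation}
We use an Agmon type estimate. Let $G=\min(P,p_0)/10$, $u=e^{G/\eps}h$ and $\varphi=e^{2G/\eps}h$. Since $|\nabla G|\le|\nabla\mathsf U|/9$, Young's inequality in \eqref{weak} gives
\[
\int|\nabla u|^2\le\frac2{\eps^2}\int u^2\big(|\nabla G|^2+2|e|^2+2|e||\nabla G|\big)\le\frac1{2\eps^2}\int u^2|\nabla\mathsf U|^2 .
\]
Expanding $\int|\nabla u-u\nabla\mathsf U/\eps|^2\ge0$ and integrating by parts gives
\[\int|\nabla u|^2\ge\int u^2\big(\eps^{-2}|\nabla\mathsf U|^2-\eps^{-1}\Delta\mathsf U\big).\]
Since $\Delta\mathsf U$ is bounded, we obtain $\int u^2(|\nabla\mathsf U|^2-C\eps)\le0$. Now $|\nabla\mathsf U|$ is bounded below on $\{P\ge p_0/2\}$. Thus, for small $\eps$,
\[\int_{P\ge p_0/2}u^2\le\int_{P<p_0/2}u^2.\]
Taking also $\varphi=h$ in \eqref{weak}, we conclude that
\begin{equation}\label{small}
\int_{P\ge p_0}h^2\le e^{-p_0/(10\eps)}\int h^2,\qquad\int|\nabla h|^2\le\frac4{\eps^2}\int h^2|e|^2\le e^{-c/\eps}\int h^2 .
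\end{equation}

Every sublevel set of $\mathsf U$ is connected. Indeed, each orbit of $-\nabla\mathsf U$ accumulates on $\Gamma$, and $\mathsf U=\sigma f$ is monotone along $\Gamma$. This yields a Poincar\'e inequality with a subexponential constant, as in \cite{HKS}. We recall the argument.

Let $D$ be a sublevel set of $\mathsf U$ that contains $\{P\le p_0\}$. Given $\eta>0$, cover $D$ by finitely many open balls meeting $D$, on each of which $\mathsf U$ oscillates by at most $\eta$. Any two of them, $B'$ and $B''$, are joined by a chain of overlapping balls on which $\mathsf U\le\sup_{B'\cup B''}\mathsf U+\eta$. Apply the ordinary Poincar\'e inequality on this chain, and use $Z_\eps\ge c_\eta e^{-2(\min\mathsf U+\eta)/\eps}$. Summing over pairs of balls gives
\[
\iint_{D\times D}|h(x)-h(x')|^2\,\pi^\eps(dx)\pi^\eps(dx')\le C_\eta e^{C\eta/\eps}\int|\nabla h|^2 ,
\]
with $C$ independent of $\eta$. Choose $\eta$ small, and use \eqref{small} together with $\pi^\eps(D^c)\le e^{-c/\eps}$. We get $\int(h-1)^2\le e^{-c'/\eps}\int h^2$. Since $\int h^2=1+\int(h-1)^2$, this proves \eqref{chi}.

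Fix an open ball $O$ centred at $p$, and a larger concentric closed ball $O'$ on which $f=\delta$. Note that $\min\mathsf U=0$. If $\sigma=0$, then $\mathsf U(p)=0$, so \eqref{chi} gives
\begin{equation}\label{s0}
\lim_{\eps\to0}\eps\log\nu_s^\eps(O)=0 .
\end{equation}
If $\sigma=1$, then $\mathsf U\ge\delta$ on $O'$. By \eqref{chi} and the Cauchy-Schwarz inequality, $\nu_s^\eps(O')\le2\pi^\eps(O')^{1/2}$. Hence
\begin{equation}\label{s1}
\limsup_{\eps\to0}\eps\log\nu_s^\eps(O')\le-\delta .
\end{equation}
The sets $O,O'$ and the number $\delta$ do not depend on $s$.

{\bf Step 3: oscillation.} For fixed $\eps$, the measure $\nu_s^\eps$ depends weakly continuously on $b_s$ in the uniform norm. This follows from the common Lyapunov function $|x|^2$ and uniqueness of the invariant law. Changing $s$ only on $(-\infty,-R)$ changes $b_s$ by at most $\sup_{P\le e^{-R}}|\nabla f|$, which tends to zero as $R\to\infty$.

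We choose $s_j$, $\eps_j<1/j$ and $R_j\uparrow\infty$ inductively. The function $s_j$ is eventually equal to $0$ for even $j$ and to $1$ for odd $j$, and $s_{j+1}=s_j$ on $[-R_j,\infty)$. Given $s_j$, use \eqref{s0} or \eqref{s1} to choose $\eps_j$ such that, for $s=s_j$,
\begin{equation}\label{osc}
\eps_j\log\nu_s^{\eps_j}(O)>-1/j\quad(j\text{ even}),\qquad\eps_j\log\nu_s^{\eps_j}(O')<-\delta/2\quad(j\text{ odd}).
\end{equation}
Both conditions are open for weak convergence. We can therefore choose $R_j$ so large that the $j$-th condition holds for every admissible $s$ that agrees with $s_j$ on $[-R_j,\infty)$. The limit $s=\lim s_j$ satisfies \eqref{osc} for all $j$.

Suppose $\nu_s^\eps$ satisfied the LDP with a rate function $I$. The upper bound along even $j$ would give $\inf_{\overline O}I=0$. The lower bound for $\operatorname{int}O'\supset\overline O$ would then contradict \eqref{osc} along odd $j$. So $b=b_s$ has the required properties. \hfill$\Box$

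\end{document}
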